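# The Critical Smoothness for Dual Billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the dual billiard map of a convex curve $\Gamma$ whose radius of curvature $\rho$ is positive and of class $C^r$. If $r>3/2$, invariant circles accumulate both on $\Gamma$ and at infinity, so every orbit is bounded. If $r<3/2$, a generic $\Gamma$ has no invariant circle at all, and some orbit tends to infinity. Thus the critical smoothness of $\Gamma$ in the Moser–Neumann problem is $C^{7/2}$. The same threshold governs the stability of the associated impact oscillator.

## §0 Introduction

The dual billiard map reflects a point outside a convex curve $\Gamma$ in the point of contact of its oriented supporting line. It is an area-preserving twist map. An *invariant circle* will always mean one that surrounds $\Gamma$. Moser and Neumann asked whether an orbit can be unbounded.

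Smooth curves have many invariant circles, by work of Moser [Ms] and Douady [D]. In the form given in [B, Theorem 4.1], circles exist near infinity if $\rho\in C^r$ with $r>4$, and near $\Gamma$ if $r>5$ and $\rho>0$. In the other direction, Boyland [B, Theorem 4.3] showed that there are none near $\Gamma$ if $\rho$ vanishes or jumps somewhere (see also [GK]). Unbounded orbits were found for kites by Schwartz [Sc] and for the half-disk by Dolgopyat and Fayad [DF]. Recently Sorrentino [So] proved that a $C^1$-generic, centrally symmetric, strictly convex curve has no invariant graphs and has escaping orbits. For his curves $\rho$ is a purely singular measure.

We locate the transition between the two kinds of behavior. Let $\mathcal R^r$ be the set of positive functions in the $C^r$-closure of $C^\infty(S^1)$ that satisfy the closing condition $\int\rho e^{ix}\,dx=0$.

**Main Theorem:** *Let $\Gamma$ have radius of curvature $\rho>0$.*

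*(a) If $\rho\in C^r$ with $r>3/2$, then every neighborhood of $\Gamma$, and every neighborhood of infinity, contains invariant circles whose union has positive area. In particular, all orbits are bounded.*

*(b) If $0\le r<3/2$, then for a residual set of $\rho\in\mathcal R^r$ there is no invariant circle, and there is an orbit that tends to infinity.*

The curve itself is of class $C^{r+2}$, so (b) includes $C^3$ curves of positive curvature arbitrarily close to an ellipse. We do not decide the case $r=3/2$.

In (a) the map may have fewer than three derivatives, which is Herman's threshold for a circle of prescribed rotation number [H1], [H2]. The gain comes from not prescribing the rotation number. Heuristically, if $p$ is the height function of $\Gamma$, the resonances of order $q$ occupy a set of size $q|\hat p_q|^{1/2}$. By Parseval's identity these sizes are summable when $p\in C^s$ with $s>7/2$.

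Section 1 collects background. Section 2 proves (a), using an inequality of large sieve type in place of Parseval's identity. Section 3 shows that a random perturbation destroys all circles at once. Section 4 produces the escaping orbit and ends with the impact oscillator.

## §1 Background

**§1.1 The recursion relation.** We follow [B, §§1–3]. The height function satisfies $p+p''=\rho$. Take supporting lines with normal angles $x$ and $y=x+\delta$, where the *step* $\delta$ lies in $(0,\pi)$. The distances from their intersection to the two contact points are
$$R(x,y)=\frac{p(y)-p(x)\cos\delta}{\sin\delta}-p'(x),\qquad L(x,y)=\frac{p(x)-p(y)\cos\delta}{\sin\delta}+p'(y).$$
Here $R$ increases with $y$, and $L$ decreases with $x$. Orbits are the sequences with
$$L(x_{n-1},x_n)=R(x_n,x_{n+1})=:\ell_n. \tag{1.1}$$
They are the stationary configurations of
$$h(x,y)=\frac{2p(x)p(y)-(p(x)^2+p(y)^2)\cos\delta}{2\sin\delta},\qquad -h_{12}=\frac{LR}{\sin\delta}.\tag{1.2}$$
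Up to a *coboundary* $G(y)-G(x)$, this is the area between $\Gamma$ and the two lines.

A *Jacobi field* is a solution of the linearization of (1.1). With $\delta_n=x_{n+1}-x_n$, this equation is
$$\frac{\ell_{n+1}u_{n+1}}{\sin\delta_n}+\frac{\ell_{n-1}u_{n-1}}{\sin\delta_{n-1}}=\big(2\rho(x_n)-\ell_n(\cot\delta_n+\cot\delta_{n-1})\big)u_n.\tag{1.3}$$
Let $Q$ be the second variation of the action, and put $b_n=-h_{12}(x_n,x_{n+1})$. If $u$ is a positive Jacobi field and $\chi$ has finite support, then
$$Q(u\chi)=\sum b_nu_nu_{n+1}(\chi_{n+1}-\chi_n)^2.\tag{1.4}$$
Call $\sum 1/(b_nu_nu_{n+1})$ the *resistance* of a time interval. Suppose $\chi$ falls from $1$ to $0$ on each side, linearly in the resistance, across resistance at least $\Lambda$. Then $Q(u\chi)\le2/\Lambda$. When $b_n\approx1$, Hölder's inequality shows that an interval of length $T$ has resistance $\gtrsim T^3/(\sum u_n)^2$.

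**§1.2 Invariant circles.** By Birkhoff's theorem [B, Theorem 1.1], an invariant circle is given by $x_{n+1}=g(x_n)$ for a lifted circle homeomorphism $g$. If its steps lie in $[a,\pi-a]$, then $g$ is bi-Lipschitz, with constants depending only on $a$ and on upper and lower bounds for $\rho$. For almost every $x$, the sequence $u_n=(g^n)'(x)$ is a positive Jacobi field.

Let $U'(x)=h_2(g^{-1}x,x)$. For a suitable constant, the function $\hat h(x,y)=h(x,y)+U(x)-U(y)-\text{const}$ satisfies
$$0\le \hat h(x,y)\le C\,(y-gx)^2\tag{1.5}$$
on compact ranges of steps. Indeed, its gradient vanishes on the graph of $g$, and $h_{12}<0$.

## §2 Existence of invariant circles

Let $p\in C^s$ with $s=7/2+\kappa$ and $0<\kappa<1/2$. Fix $\eta\ll\kappa$, let $\epsilon$ be small, and put $\sigma_k=\epsilon^{(1+\eta)^k}$. Constants in $\lesssim$ and $\approx$ are independent of $\epsilon$ and $k$. At stage $k$, we write $A\preceq B$ if $A\lesssim\sigma_k^{-C\eta}B$ with an absolute constant $C$.

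**§2.1 Approximating generating functions.** We treat the two ends together.

- Near $\Gamma$, put $t=y-x$ and $J=[\epsilon,2\epsilon]$, and normalize generating functions by the factor $\epsilon^{-1}$.
- Near infinity, put $t=\pi-(y-x)$ and $J=[\pi-2\epsilon,\pi-\epsilon]$, and use the factor $\epsilon^3$.

Let $\mathcal D_k$ be the complex domain $|\mathrm{Im}\,x|,|\mathrm{Im}\,y|<\sigma_k$, $\epsilon/C<\mathrm{Re}\,t<C\epsilon$.

Let $p_k$ be the de la Vallée-Poussin truncation of $p$ to frequencies at most $1/\sigma_k$. Then $f_k=p_{k+1}-p_k$ has no frequencies below $1/(2\sigma_k)$, and $|f_k|\lesssim\sigma_k^s$ for $|\mathrm{Im}\,x|<\sigma_{k+1}$. For $k\ge1$, let $H_k$ be the normalized function (1.2) of $p_k$. Its twist $-\partial_1\partial_2H_k$ is bounded on $\mathcal D_k$ and is $\approx1$ at real points.

For $k=0$ we use an integrable model, in the manner of Lazutkin [L]. Near $\Gamma$, the area for $p_0$ equals
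$$\frac1{\sin t}\iint_{x<\alpha<\beta<y}\sin(\alpha-x)\sin(y-\beta)\rho_0(\alpha)\rho_0(\beta)\,d\alpha\,d\beta,$$
where $\rho_0=p_0+p_0''$. Expand about the midpoint. The linear terms cancel and $\rho_0''=O(\epsilon^{s-4})$. So the area is $(\xi(y)-\xi(x))^3/24+O(\epsilon^{s+1})$, where $\xi'=\rho_0^{2/3}$.

Near infinity, write $p_0=e+o$ with $e$ periodic and $o$ antiperiodic under $x\mapsto x+\pi$. With $m=x-t/2$,
$$h=\frac{(p_0(x)+p_0(y))^2}{2\sin t}+O(\epsilon)=\frac{2e(m)^2}{t}+2(eo')(m)+O(\epsilon).$$
The second term is the coboundary $(eo')(x)-(eo')(y)$, up to $O(\epsilon)$. The first is $2/(\xi(x+\pi)-\xi(y))+O(\epsilon)$, where $\xi'=e^{-2}$.

In both cases let $H_0$ be the normalized main term. Let $\varphi_0$ be the inverse of $\xi$, rescaled to be the lift of a circle map. Then $H_0(\varphi_0(\theta),\varphi_0(\theta'))$ depends only on $\theta'-\theta$.

Put $F_k=H_{k+1}-H_k$. Modulo coboundaries, $|F_k|\preceq\sigma_k^s$ on $\mathcal D_{k+1}$. Since (1.2) is quadratic in $p$, for $k\ge1$ we have more precisely
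$$F_k=f_k(x)W(x,y)+f_k(y)\tilde W(x,y)+F_k^*,\qquad |F_k^*|\preceq\sigma_k^{2s-2}.\tag{2.1}$$
Here $W$ and $\tilde W$ are the normalized $R$ and $L$ of $p_{k-1}$. They are bounded on $\mathcal D_{k-1}$.

**§2.2 The Newton step.** Put $d_q=|e^{iq\omega}-1|$. Let $G_0$ be the set of $\omega\in J$ with $d_q\ge\max(|q|,1/\epsilon)^{-1-\eta}$ for all $q\ne0$. The rest of $J$ has measure $o(\epsilon)$.

Write $\nabla f=f-f(\cdot-\omega)$, and let $\|\cdot\|_\sigma$ be the supremum norm on $|\mathrm{Im}\,\theta|<\sigma$. For $K\ge1/\epsilon$, the points $q\omega$ with $|q|\le K$ are $cK^{-1-\eta}$-separated. Cauchy–Schwarz then gives Rüssmann's estimate [R] for $f$ of mean zero:
$$\|\nabla^{-1}f\|_{\sigma-d}\lesssim d^{-1-\eta}\|f\|_\sigma\qquad(d<\sigma\le\epsilon).\tag{2.2}$$

For a lifted circle map $\varphi$, put $H^\varphi(\theta,\theta')=H(\varphi(\theta),\varphi(\theta'))$ and $b=-H^\varphi_{12}$. Define
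$$E[H,\varphi](\theta)=H_1^\varphi(\theta,\theta+\omega)+H_2^\varphi(\theta-\omega,\theta)=\frac{d}{d\theta}H^\varphi(\theta,\theta+\omega)-\nabla\big(H_2^\varphi(\theta,\theta+\omega)\big).\tag{2.3}$$
This has mean zero and is unaffected by coboundaries. Its vanishing says that $g=\varphi(\varphi^{-1}+\omega)$ is an invariant circle. Put $|E|_\sigma=\inf\{\|G\|_\sigma:E=\nabla G\}$.

Call $\varphi$ *$\sigma$-regular* for $H$ if $\varphi$ and $H^\varphi$ are real and holomorphic for $|\mathrm{Im}\,\theta|<\sigma$, $|\theta'-\theta-\omega|<\sigma$, and satisfy $|\varphi'|\approx1$ and $\mathrm{Re}\,b\approx|b|\approx1$ there.

Suppose $E[H,\varphi]=\nabla G$. Let $\psi=\mathrm{id}+w$, $v=w(\cdot+\omega)-w$ and $a(\theta)=b(\theta,\theta+\omega)$. If $\|w\|\ll d$, Taylor's formula on a strip narrower by $d$ gives
$$E[H,\varphi\circ\psi]=\nabla\Big(\psi'\cdot\big(G\circ\psi-(a\circ\psi)v\big)\Big)+O\Big(\frac{(\|G\|+\|b\|\,\|v\|)\|v\|}{d}\Big).\tag{2.4}$$
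To see this, expand $H_1^\varphi$ and $H_2^\varphi$ to first order in $v$. Then use $\psi(\theta)-\omega=\psi(\theta-\omega)+v(\theta-\omega)$ and $\nabla\psi'=O(\|v\|/d)$. The formula requires no lower bound on $b$.

The following lemma uses the Lagrangian scheme of Levi and Moser [LM].

**Lemma 2.1:** *Let $\varphi$ be $\sigma$-regular and let $\gamma=|E[H,\varphi]|_\sigma\le\sigma^{2+2\eta}$. Then $E[H,\varphi\circ(\mathrm{id}+w)]=0$ for some $w$ with $\|\nabla w\|_{\sigma/4}\lesssim\gamma$ and $\|w\|_{\sigma/4}\lesssim\gamma\sigma^{-1-\eta}$.*

**Proof:** Choose the constant $c$ so that $v=(G-c)/a$ has mean zero, and solve for $w$ by (2.2). Then $\|v\|\lesssim\gamma$, $\|w\|\lesssim\gamma d^{-1-\eta}$, and $G\circ\psi-(a\circ\psi)v=c+O(\gamma\|w\|/d)$. By (2.4) and (2.2), the new value of $\gamma$ is $\lesssim\gamma^2d^{-2-\eta}$. Iterate, with $d$ a small multiple of $2^{-j}\sigma$ at the $j$th step. ∎

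Put $\tau_k=\sigma_k^{1+\eta/4}$. We shall construct closed sets $G_0\supset G_1\supset\cdots$ and, for $\omega\in G_k$, maps $\varphi_k$ that are $\tau_k$-regular for $H_k$ and satisfy
$$E[H_k,\varphi_k]=0,\qquad \varphi_{k+1}=\varphi_k\circ(\mathrm{id}+w_k),\qquad \|\nabla w_k\|\preceq\sigma_k^{2+\kappa},\quad\|w_k\|\preceq\sigma_k^{1+\kappa}.\tag{2.5}$$
Since $\sum\|w_k'\|$ is small, the regularity constants stay uniform. In the next two subsections we assume that the construction has reached level $j$. We write $\tau=\tau_j$, and $g_\omega$ for the circles of that level.

**§2.3 Orbits near the circles.** Use the coordinates $(x,y)=(\varphi_j(\theta),\varphi_j(\theta+\omega+v))$. Orbits of $H_j$ satisfy
$$\theta_{n+1}=\theta_n+\omega+v_n,\qquad a(\theta_n)v_n=a(\theta_{n-1})v_{n-1}+O(|v_{n-1}|^2/\tau).$$
Let $|\mathrm{Im}\,\theta_0|\le\tau/4$ and $|v_0|\le c\tau/N$. By induction, the orbit is defined and holomorphic for $|n|\le N$, and $a(\theta_n)v_n$ stays close in ratio to $a(\theta_0)v_0$.

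At $v_0=0$ we have $\partial\theta_n/\partial v_0=a(\theta_0)\sum_{i<n}1/a(\theta_0+i\omega)$. After decreasing $c$, Cauchy's estimates therefore give, for real data and $1\le n\le N$,
$$v_n\approx v_0,\qquad \partial\theta_n/\partial v_0\approx n.\tag{2.6}$$

**Lemma 2.2:** *For $\omega<\omega'$ in $G_j$ and all $x$, we have $g_{\omega'}(x)-g_\omega(x)\approx\omega'-\omega$, uniformly in $j$.*

**Proof:** This is clear for $j=0$. Passing to level $j$ moves each circle by $\preceq\sigma_j^{2+\kappa}$. If $\omega'-\omega\ge\sigma_j^{2+\kappa/2}$, the ratio of the two sides therefore changes by at most $\sigma_j^{\kappa/4}$, which is summable.

Otherwise $\gamma=\max|g_{\omega'}-g_\omega|\lesssim\sigma_j^{2+\kappa/2}$, and we argue afresh. Put $N=c\tau/\gamma$. Choose $1\le n\le N$ with $\mathrm{dist}(n\omega',2\pi\mathbb Z)\lesssim1/N$. The Diophantine condition gives $n\gtrsim N^{1-\eta}$.

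Follow any orbit of $g_{\omega'}$ in the coordinates belonging to $\omega$. The map $g_{\omega'}$ is bi-Lipschitz conjugate to a rotation, so $\theta_n-\theta_0=n\omega'+O(1/N)$. Hence
$$\frac1n\sum_{i<n}v_i=\omega'-\omega+O(N^{-2+\eta})=\omega'-\omega+o(\gamma).$$
By (2.6) the left side is comparable to $v_0$. Starting where the gap is largest gives $\gamma\lesssim\omega'-\omega$. Starting at an arbitrary point then gives the claim, with constants independent of the earlier levels. ∎

**§2.4 A large sieve inequality.** Let $f=f_{j+1}$. Let $\Psi$ be $f(x)W(x,y)$ or $f(y)W(x,y)$, with $W$ bounded and holomorphic on $\mathcal D_j$. Let $\Phi$ be the map $(x_0,x_1)\mapsto(x_1,x_2)$ defined by $H_j$. Put $S_N=\sum_{n<N}\Psi\circ\Phi^n$ and $M=\lceil\sigma_j^{-\eta/4}\rceil$.

**Proposition 2.3:** *If $N\le\sigma_j^{-3}$ is a power of $M$, then*
$$\int_{G_j}\int_0^{2\pi}|S_N(x,g_\omega x)|^2\,dx\,d\omega\lesssim\epsilon N\sup|f|^2.$$

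**Proof:** Normalize $\sup|f|=1$. The map $\Phi$ preserves $\mu=-\partial_1\partial_2H_j\,dx\,dy$, which is comparable to area. Fix constants $c_2\ll c_1\ll1$. Let $K_N$ be the set of $(x,y)$ with $|y-g_\omega x|\le c_2\tau/N$ for some $\omega\in G_j$. By Lemma 2.2 it suffices to bound $I(N)=\int_{K_N}|S_N|^2d\mu$. Clearly $I(1)\lesssim\epsilon$.

Choose a maximal $\tau c_2/N$-separated set $\{\omega_i\}$ in $G_j$. In the coordinates of $\omega_i$, let $\chi_i$ be a fixed smooth bump function of $Nv/(c_1\tau)$. By Lemma 2.2, the sets $\{\chi_i=1\}$ cover $K_N$, and the supports have bounded overlap. By (2.6), the first $N$ images of these supports lie in $K_{N/M}$.

Take $\Psi=f(x)W$ and $0\le m<n<N$ with $n-m\ge N/M$. In the integral
$$\int\chi_i\cdot(\Psi\circ\Phi^m)\,\overline{(\Psi\circ\Phi^n)}\,d\mu$$
change variables to time $m$, fix $\theta_m$, and integrate in $z=Nv_m/\tau$. The factor $f(x_m)$ is constant. By §2.3, every other factor except $f(x_n)$ has bounded $z$-derivatives of each order. Moreover $\partial_zx_n\approx\tau(n-m)/N\ge\tau/M$, and the higher derivatives of $x_n$ are $O(\partial_zx_n)$.

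The $A$th primitive of $f$ is $O(\sigma_{j+1}^A)$. So $A$ integrations by parts bound the integral by
$$C_A(M\sigma_{j+1}/\tau)^A\mu(\mathrm{supp}\,\chi_i)\lesssim\sigma_j^{A\eta/2}\mu(\mathrm{supp}\,\chi_i).$$
For $\Psi=f(y)W$, use the times $m+1$ and $n+1$ instead.

Split $S_N$ into $M$ consecutive blocks. Non-adjacent blocks are almost orthogonal for each weight $\chi_i$. Summing over $i$ and using the invariance of $\mu$, we obtain, for large $A$,
$$I(N)\le CM\,I(N/M)+\epsilon.$$
This is iterated at most $12/\eta$ times. ∎

**§2.5 Proof of part (a).** At stage $k$ put $K=\sigma_{k+1}^{-1-\eta/8}$. On the strip of width $1/K$, the Fourier modes $|q|>K$ of the functions below are negligible, by analyticity. We claim that, after removing from $G_k$ a set of measure $\lesssim\epsilon\sigma_k^\eta$,
$$|E[F_k,\varphi_k]|_{1/(2K)}\preceq\sigma_k^{s-3/2}=\sigma_k^{2+\kappa}.\tag{2.7}$$
The last term of (2.3) is harmless, since $|\partial_2F_k|\preceq\sigma_k^{s-1}$.

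Let $k=0$, and let $c_q(\omega)$ be the Fourier coefficients of $F_0^{\varphi_0}(\theta,\theta+\omega)$. This function is analytic in $\omega$ on the scale $\sigma_1$, so $\sum_q\sup_J|c_q|^2\preceq\epsilon^{2s}$. Also $\int_{G_0}|q|d_q^{-1}d\omega\preceq1$ for $0<|q|\le K$. Therefore
$$\int_{G_0}\sum_{0<|q|\le K}|q|\,|c_q|\,d_q^{-1}\,d\omega\preceq\epsilon^{s-1/2},$$
and Markov's inequality gives (2.7).

Let $k\ge1$. Apply Proposition 2.3, with $j=k-1$, to the first two terms of (2.1). Remove those $\omega$ for which one of the inner integrals exceeds $N\sigma_k^{2s-\eta}$. For a remaining $\omega$, let $c_q$ be the Fourier coefficients of $\Psi^{\varphi_{k-1}}(\theta,\theta+\omega)$. Parseval's identity gives
$$\sum_{d_q\le2/N}|c_q|^2\preceq\sigma_k^{2s}/N.$$
The number of $|q|\le K$ with $d_q\le2/N$ is $\preceq K/N$ for the relevant values $N\preceq K$. Apply Cauchy–Schwarz on each range $2/(MN)<d_q\le2/N$. The result is
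$$\sum_{0<|q|\le K}|c_q|/d_q\preceq\sigma_k^sK^{1/2}.$$
The term $F_k^*$ contributes $\preceq\sigma_k^{2s-4}$, by (2.2). Hence $|E[F_k,\varphi_{k-1}]|_{1/K}\preceq\sigma_k^{s-3/2}$. Now (2.4), with $H=F_k$ and $w=w_{k-1}$, gives (2.7).

Since $E[H_{k+1},\varphi_k]=E[F_k,\varphi_k]$, Lemma 2.1 yields (2.5) at the next level. The set $G=\bigcap G_k$ has measure at least $\epsilon/2$. For $\omega\in G$ the maps $\varphi_k$ converge in $C^1$, and the limit defines an invariant circle for $p$. Lemma 2.2 passes to the limit, so these circles fill positive area. They approach $\Gamma$, or infinity, as $\epsilon\to0$. ∎

## §3 The non-existence of invariant circles

**§3.1 Random curves.** Fix $s\in(3.4,3.5)$ with $s>r+2$, and now put $\kappa=7/2-s$. Let $\beta\ge0$ be smooth, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$.

A *cell* of size $\lambda_k=2\pi2^{-k}$ is centered at a multiple $c$ of $\lambda_k$ and carries the function
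$$\lambda_k^s\,\beta(y)\,(\xi_0+\xi_1y+\xi_2y^2),\qquad y=(x-c)/\lambda_k.$$
Its *core* is the set $|y|\le1$. The vectors $\xi\in\mathbb R^3$ of different cells are independent standard Gaussians, conditioned on $|\xi|\le k$. Let $V$ be the sum over all cells with $k\ge k_0$. It is small in $C^{s'}$, for any given $s'<s$, once $k_0$ is large. The joint density of the coefficients of one size is at most twice the Gaussian density.

**Theorem 3.1:** *Let $p_*$ be smooth with $p_*+p_*''>0$, let $a>0$, and let $k_0$ be large. Almost surely, $p=p_*+V$ has no invariant circle with all steps in $[a,\pi-a]$.*

In this section circles have steps in $[a,\pi-a]$, and other configurations have steps in $[a/2,\pi-a/2]$. Thus $\ell_n\approx b_n\approx1$, and consecutive terms of a positive Jacobi field are comparable. Almost sure statements will follow from summable probability bounds by the Borel–Cantelli lemma.

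The proof measures the sums $\sum_{|n|\le N}u_n$ along a hypothetical circle. After three preliminary lemmas, §3.4 shows that these sums grow more slowly than any power of $N$. Then §3.5 shows that this is impossible.

Given a positive Jacobi field $u$, the solution of (1.3) with values $0,1$ at times $i,i+1$ is
$$b_iu_iu_j\sum_{i\le l<j}\frac1{b_lu_lu_{l+1}}.\tag{3.1}$$
Variation of constants gives the following.

**(S)** If $N^{-A}\le u\le N^A$ on a segment of length at most $N$, then the segment and the field are determined to within $N^{-D}$ by their initial data to within $N^{-D'}$, where $D'=D'(A,D)$.

So initial data may be taken from a deterministic set of polynomial size.

For a circle $g$, put $d_N(x)=\min_{0<|n|<N}\mathrm{dist}(g^nx,x)$. Suppose the rotation number is irrational, with continued fraction denominators $q_k$. Then $d_{q_{k+1}}(x)=\min_\pm\mathrm{dist}(g^{\pm q_k}x,x)$, and $S^1$ is covered by $O(q_{k+1})$ arcs joining a point to its $q_k$th iterate. A point of such an arc that moves by at most $t$ under $g^{\pm q_k}$ is within $t$ of an endpoint. Hence
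$$\mathrm{Leb}\{d_{q_k}\le t\}\lesssim q_kt.\tag{3.2}$$

**§3.2 Close returns and strong contraction.** The first lemma combines Mather's comparison of minimal actions [M1] with the isolation argument of [MVV].

**Lemma 3.2:** *Almost surely, no invariant circle consists of periodic points. Moreover, every circle with irrational rotation number satisfies $d_{q_{k+1}}(x)\ge q_k^{-1.8}$ for almost every $x$ and all large $k$.*

**Proof:** Fix a cell size $\lambda$ and integers $0<l<q\le1/\lambda$. Fix an arc $J$ of length about $\lambda^{0.999}$ from a partition of $S^1$, and $m$ cells of size $\lambda$ with disjoint supports whose cores meet $J$.

Let $W_i$ be the infimum of the action over configurations $x_0,\dots,x_q=x_0+2\pi l$ that have $x_0$ in the $i$th core and $x_1,\dots,x_{q-1}$ outside the $m$ supports. Of these $m$ cells, $W_i$ depends only on the $i$th. The derivative of the action with respect to $p(x_0)$ is $L+R\approx1$. So $W_i$ increases with the coefficient $\xi_0$ of that cell at rate $\gtrsim\lambda^s$.

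The $W_i$ are therefore all finite and within $\lambda^{3.53}$ of one another with probability $\lesssim\lambda^{0.03(m-1)}$. There are $\lesssim\lambda^{-3-0.001m}$ choices. Thus, for a large fixed $m$, this almost surely never happens at small $\lambda$.

Call $x$ *bad* if $d_q(x)\ge C\lambda^{0.999}$ and $|g^{\pm q}x-x\mp2\pi l|\le\lambda^{1.77}$ for one choice of sign. By (1.5), closing up the orbit of a bad point gives an action within $C\lambda^{3.54}$ of a lower bound valid for all such closed configurations. So the bad points of $J$ meet only $O(m)$ cores. Hence the bad points have total measure $\lesssim\lambda^{0.001}$.

On a circle of periodic points every point is bad for small $\lambda$, which is impossible. In the irrational case take $q=q_k$ and $\lambda\approx q^{-1.01}$. By (3.2), the inequality $d_{q_{k+1}}\ge q_k^{-1.8}$ fails on a set of measure $\lesssim q_k^{-0.001}$. This is summable in $k$. ∎

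**Lemma 3.3:** *Almost surely, for almost every $x$ and all large $N$, no invariant circle has all three of the following properties at $x$:*

- *$d_N(x)\ge N^{-2}$;*
- *$u_n\le N^3$ for $|n|<N$;*
- *$u_n<N^{-50}$ for some $0<n<N$, and also for some $-N<n<0$.*

**Proof:** By Fubini's theorem it suffices to bound the probability for a fixed $x$. Take a cell of size $\approx N^{-3}$ with $x$ in its core. Given all other cells, $(p,p',p'')(x)$ has density $\lesssim N^{23}$. Fix also $p(x)$. We estimate the area of the set of possible $(p'(x),p''(x))$.

Consider *half-orbits* $x=x_0,x_1,\dots,x_n$ whose later points avoid the support of the cell. Normalize Jacobi fields by $\ell_0u_0=1$. At times $1,\dots,n-1$, equations (1.1) and (1.3) then do not involve $p'(x)$ or $p''(x)$. Let $t_j$ be the Jacobi field with $t_0=0$ and $t_1=1$, and put $\Lambda=N^{49}$.

Let $Y_n$ be the set of $x_1$ whose half-orbit of length $n$ has these properties:

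- it carries a normalized field with $0<u\lesssim N^3$;
- $t_j$ first exceeds $\Lambda$ at $j=n$;
- it lies weakly above every half-orbit of length $n$ with smaller $x_1$.

If a circle as in the statement exists, then $g(x)\in Y_n$ for some $n<N$. Indeed, $t_j\gtrsim1/u_j$ by (3.1), and orbits that start below the circle stay below it.

Let $\Delta_j$ be the difference of two half-orbits from $Y_n$. By (3.1),
$$\Delta_j=t_j\Big(\Delta_1+O\big(N^4\max_{i\le j}\Delta_i^2\big)\Big).$$
Put $\delta=\Lambda^{-2}N^{-5}$. If $\Delta_1\ge\delta$, it follows that $\max\Delta_j\ge\delta\Lambda/2$. The half-orbits in $Y_n$ are ordered, and $\sum x_j$ has range $O(N^2)$. So $\bigcup_nY_n$ is covered by $O(N^8\Lambda)$ pieces, each of diameter at most $\delta$ and contained in a single $Y_n$.

Within a piece, $|\Delta_j|\lesssim\delta\Lambda$. Two normalized fields therefore satisfy
$$\tilde u_n-u_n=t_n\big(\tilde u_1-u_1+O(N^7\delta\Lambda)\big),$$
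and so $|\tilde u_1-u_1|\lesssim N^3/\Lambda$.

The same holds in negative time. By (1.1) and (1.3) at time $0$, a pair of pieces determines $p'(x)$ to within $O(\delta)$ and $p''(x)$ to within $O(N^3/\Lambda)$. The area is thus $\lesssim(N^8\Lambda)^2\delta N^3/\Lambda=N^{14}/\Lambda$. The probability is $\lesssim N^{-12}$. ∎

**§3.3 Degeneracy of the second variation.** The next lemma is in the spirit of Wegner's estimate [W] for random Schrödinger operators. For an orbit segment, let $S$ be the set of times at which it is at distance at least $\lambda$ from all its other points.

**Lemma 3.4:** *Given $A$, there is a $C$ with the following property for each $m$ and all large $N$. Fix $\lambda\in[N^{-2},N^{-1}]$, $\zeta\in[N^{-2},1]$, and disjoint time intervals $I_1,\dots,I_m$. Consider the event that some orbit segment of length at most $N$ has these intervals in its interior, carries a Jacobi field with $N^{-A}\le u\le N^A$, and satisfies, for every $i$,*
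$$Q(\psi)\le\zeta\lambda^{s-2}\Big(\sum_{n\in S}\psi_n^4\Big)^{1/2}\tag{3.3}$$
*for some $\psi=u\chi$, with $\chi\ge0$ unimodal, of maximum one, and supported in $I_i$. This event has probability at most $N^C(\zeta\log^3N)^m$.*

**Proof:** By (S), at the cost of a factor $N^C$ we may fix the length, the initial point in the plane, and the first two values of $u$. In doing so we halve $\lambda$, change $\zeta$ by a constant factor, and add $N^{-D}\sum\psi_n^2$ to $Q$. With this addition, $Q\ge0$ on the event.

To each $n\in S$ assign the nearest cell of a fixed size $\lambda_k\approx\lambda/20$. Its support contains no other point of the segment. Condition on the list of these times and cells, and on all coefficients of other cells.

The incoming point $z$ determines $(x_n,\ell_n)$ through the equations
$$p(x_n)=z\cdot(\cos x_n,\sin x_n),\qquad p'(x_n)=z\cdot(-\sin x_n,\cos x_n)+\ell_n.$$
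For given $(x_n,\ell_n)$ these confine the coefficient vector of the cell to a line. Along this line $p''(x_n)$ varies at a rate $\approx\lambda^{s-2}$. The Jacobian of the equations in $(x_n,\ell_n)$ has modulus $\ell_n$, which is constant on the line.

Apply the coarea formula successively in $n$. It shows that, conditionally on the orbit, the coordinates $\tau_n$ along these lines are independent standard Gaussians, apart from the truncation. Outside an event of probability $N^{-c\log N}$, all vectors of this size have $|\xi|\le k/2$. The truncation then costs a factor of at most $2$. So we may assume that
$$Q(\psi)=Q_0(\psi)+\sum_{n\in S}\alpha_n\tau_n\psi_n^2,\qquad\alpha_n\approx\lambda^{s-2},$$
where $Q_0$ and $\alpha_n$ are fixed and the $\tau_n$ are Gaussian.

By (1.3), $u_n$ depends only on the $\tau_j$ with $j<n$. Put $v_n=\alpha_nu_n^2$ for $n\in S$, and $v_n=0$ otherwise. Apply the exponential martingale inequality for each time interval $I$ and each dyadic size of the $\ell^2$ norm $|v1_I|$. Outside probability $N^{-c\log N}$, on our event,
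$$\Big|\sum_{I}\tau_nv_n\Big|\lesssim|v1_I|\log N\qquad\text{for all }I.$$
The level sets of $\chi$ are intervals. Integrating over the levels gives
$$\Big|\sum\tau_nv_n\chi_n^2\Big|\lesssim|v\chi^2|\log^2N.\tag{3.4}$$

For deterministic $\psi$, the variable $X_\psi=-Q(\psi)/|\alpha\psi^2|$ is Gaussian of variance one. Let $X_i$ be the supremum of $X_\psi$ over those $\psi$ supported in $I_i$ for which $|\mathbb EX_\psi|\le C\log^2N$. The $X_i$ are independent. On our event, $Q\ge0$, (3.3) and (3.4) give $-C\zeta\le X_i\le0$.

It remains to use a standard fact (cf. [CCK]). The maximum of finitely many Gaussians $Z_j$ with variance one and nonnegative means has density $\lesssim1+|x|$. Indeed, $\mathbb P(\max Z\le x\mid Z_j=x)$ is nondecreasing in $x$, so the density is $e^{-x^2/2}$ times a nondecreasing function. Shift the means and pass to the limit of finite families. This gives $\mathbb P(-C\zeta\le X_i\le0)\lesssim\zeta\log^2N$. ∎

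**§3.4 The growth of the derivatives.**

**Proposition 3.5:** *Almost surely, every invariant circle with irrational rotation number satisfies $\sum_{|n|\le N}(g^n)'(x)=N^{o(1)}$ for almost every $x$.*

**Proof:** Put $\eta=\kappa/40$. Consider the integers $N$ that equal some $q_{k+1}$ or lie in some interval $[q_k^{1.8},q_{k+1}]$. Among them choose a sequence with $N_i^{1.1}\le N_{i+1}\le N_i^2$.

Call a point *good* for $N$ if $d_N\ge N^{-1-\eta}$ there, its derivatives $u_n$ with $|n|<N$ are at most $N^3$, and they are at least $N^{-50}$ throughout one of the two time directions. Almost every $x$ is good for all large $N_i$. This follows from (3.2), Lemmas 3.2 and 3.3, and $\int u_n\,dx=2\pi$.

Choose $x$ uniformly. Independently, choose nested time intervals $I_j\ni0$ of length $2^j$, with $I_j$ equally likely to be either half of $I_{j+1}$. Put $M_j=\sum_{I_j}u_n$ and $\mu(j)=\log_2M_j$.

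The change of variables formula has the following consequence. Given the piece of orbit indexed by $I_j$, the position of $x$ in it is distributed according to the weights $u_n/M_j$. In particular, $\mathbb E(M_j/M_{j'})=2^{j-j'}$ for $j'\le j$. Hence, almost surely,
$$0\le\mu(j)-\mu(j')\le j-j'+O(\log j),\qquad\mu(0)=0.\tag{3.5}$$

Let $N=N_i$, $N^{1/3}\le2^j\le N$, and $j'=\lceil(1-\eta)j\rceil$. Divide the piece into at most $N^\eta$ blocks of length $2^{j'}$. Fix a dyadic number $\nu\ge N^{1-\kappa/2}4^{-j}/2$. Call a block *full* if its good points with weights in $[\nu,2\nu]$ have total weight at least $N^{-2\eta}$. We claim that the number of full blocks is bounded.

For an interior full block, let $\psi$ be the sequence of weights, cut off across the two neighboring blocks. By §1.1, $Q(\psi)\lesssim2^{-3j'}\le2^{-3j}N^{3\eta}$. With $\lambda=N^{-1-\eta}$, we also have
$$\lambda^{s-2}\Big(\sum_S\psi_n^4\Big)^{1/2}\ge\lambda^{s-2}N^{-\eta}\nu^{3/2}\gtrsim2^{-3j}N^{\kappa/4-5\eta/2}.$$
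So (3.3) holds with $\zeta=N^{-4\eta}$.

If there are many full blocks, take a good point in the middle one. On one side of it the field, normalized at that point, stays in $[N^{-50},N^3]$. On that side we find $m$ disjoint triples of blocks satisfying (3.3). Their positions can be chosen in $\lesssim N^{3+\eta m}$ ways. For large $m$, Lemma 3.4 excludes this and proves the claim.

There are $O(j)$ values of $\nu$. So the good points of weight at least $N^{1-\kappa/2}4^{-j}$ that lie in blocks of weight at most $j^{-4}$ have total weight $\lesssim j(j^{-4}+N^{-\eta})$. This is summable. Put $t_i=\lfloor\log_2N_i\rfloor$. We conclude that, almost surely, for large $i$ and $j\le t_i$,
$$2j-\mu(j)\ge(1-\kappa/2)\log_2N_i\quad\Longrightarrow\quad\mu(j)\le\mu(j')+O(\log j).\tag{3.6}$$

Let $t=t_{i+1}$ and $j_*=\frac12\big(\mu(t)+(1-\kappa/2)t\big)$. A bounded number of applications of (3.6) gives $\mu(t)\le\mu(\lceil j_*\rceil)+o(t)$. By (3.5),
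$$\mu(t)\le\mu(t_i)+\max(j_*-t_i,0)+o(t).$$
Write $\mu_i=\mu(t_i)/t_i$, so that $\mu_i\le1+o(1)$. If $j_*\le t_i$, then $\mu_{i+1}\le\mu_i/1.1+o(1)$. Otherwise, substituting the value of $j_*$ and using $t\le2t_i+O(1)$, we get
$$\mu_{i+1}\le1-\kappa/2-2(1-\mu_i)t_i/t+o(1)\le\mu_i-\kappa/2+o(1).$$
Thus $\mu_i\to0$, and hence $\mu(j)=o(j)$. Almost surely $I_{2j}\supset[-2^j,2^j]$ for large $j$, and the proposition follows. ∎

**§3.5 Slow growth is impossible.** We need the action beyond second order. Along an orbit on a circle, let $c(\psi)$ be the change of action when $x_n$ is replaced by $x_n+\psi_n$, with $\psi$ small and finitely supported. By (1.5), $c(\psi)$ is the sum of $\hat h$ along the new configuration, so $c(\psi)\ge0$. Put
$$D(y,d)=V(y+d)+V(y-d)-2V(y)-d^2V''(y).$$
Expand $p$ to third order at each $x_n$. The remainder at distance $d$ is $O(d^s\log(1/d))$, and the derivative of the action in $p(x_n)$ is $2\ell_n$. Therefore
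$$c(\psi)+c(-\psi)=Q(\psi)+\sum2\ell_nD(x_n,\psi_n)+O\Big(\sum\psi_n^4\Big),\tag{3.7}$$
$$8c(\psi)-c(2\psi)=2Q(\psi)+O\Big(\sum|\psi_n|^s\log(1/|\psi_n|)\Big).\tag{3.8}$$
The cubic terms cancel in both formulas.

**Proposition 3.6:** *Almost surely there is no invariant circle $g$ and arc $Y$ with both of the following properties:*

- *$\sum_{|n|\le N}u_n=N^{o(1)}$ almost everywhere on $Y$;*
- *for infinitely many $N$, the set $Z$ of points of $\bigcup_{|n|\le N}g^nY$ with $d_N\le N^{-1.05}$ has measure $\lesssim N^{-0.05}$.*

**Proof:** A large constant $K$ is chosen in Step 1. The factors $N^{o(1)}$ may be read as a fixed power of $N$ with exponent much smaller than $1/K$. The events we exclude therefore do not depend on $g$.

Call a time $n$ *heavy* if $u_n\ge N^{-0.01}$. Let $X$ be the set of $x\in Y$ for which $\sum_{|n|\le2N}u_n\le N^{o(1)}$ and $x_n\notin Z$ at all heavy times $|n|\le N$. Change variables to $x_n$. This shows that, among the points satisfying the first condition, the second fails on a set of measure at most $N^{0.01+o(1)}\mathrm{Leb}(Z)$. So $X$ fills all but $o(1)$ of $Y$.

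*Step 1: a range without heavy times.* Let $\mathrm{res}(n)$ be the resistance between times $0$ and $n$. For $x\in X$ it exceeds $N^{2.95}$ before $|n|$ reaches $N/3$. Divide $[N^{2.8},N^{2.9}]$ into $K$ zones of equal ratio.

Suppose a heavy time has its resistance in an interior zone. Cutting off across the two adjacent zones gives (3.3) with $\lambda=N^{-1.05}$ and $\zeta=N^{-1.2}$. On the relevant segment, $N^{-2}\le u\le N$. There are at most $N^{m+2}$ ways to choose $m$ consecutive time intervals and the length of the segment. So by Lemma 3.4 the number of zones that contain a heavy time is bounded independently of $K$.

Fix $K$ large. Then some zone is free of heavy times, in both directions, for a set $X'\subset X$ that fills $99\%$ of $Y$. Write this zone as $[\Lambda B^{-10},\Lambda B^{10}]$, where $B=N^{1/(200K)}$. Put
$$\theta=\Lambda^{-1/(s-2)}\le N^{-1.8},\qquad w=B\theta.$$
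Choose $x\in X'$ such that $X'$ fills $90\%$ of $[x,x+w]$.

*Step 2: the iterates are nearly affine.* We claim that, for $x\in X$, $|\tilde x-x|\le2w$ and $\mathrm{res}(n)\le\Lambda B^{-9}$,
$$|g^n\tilde x-x_n-(\tilde x-x)u_n|\le wB^{-3}u_n.\tag{3.9}$$
Take $n>0$; negative times are similar. Write $g^j\tilde x=x_j+t_ju_j$. By induction, and because $g$ is bi-Lipschitz, we may assume $|t_j|\lesssim w$ for $0\le j\le n$. Extend $t_j$ by $t_0$ for $j<0$ and by $t_n$ for $j>n$.

Let $\chi$ fall from $1$ to $0$ between resistances $\Lambda$ and $2\Lambda$, on both sides. For a constant $|t|\lesssim w$, formula (3.7) and $c\ge0$ give
$$c(tu\chi)\lesssim w^2/\Lambda+w^sN^{o(1)}\lesssim w^sN^{o(1)}.$$
Now put $\psi_j=t_ju_j\chi_j$. Between times $0$ and $n$ the perturbed configuration is an orbit of $g$, so $\hat h$ vanishes there. Hence
$$c(\psi)\le c(t_0u\chi)+c(t_nu\chi)\lesssim w^sN^{o(1)}.$$
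Since $c(2\psi)\ge0$, formula (3.8) gives the same bound for $Q(\psi)$. By (1.4) and Cauchy–Schwarz,
$$|t_n-t_0|^2\le\mathrm{res}(n)\,Q(\psi)\lesssim w^2B^{s-11}N^{o(1)}.$$
This proves (3.9).

Suppose also that $\tilde x\in X\cap[x,x+w]$. Apply (3.9), at both $x$ and $\tilde x$, to the point $\tilde x+w$. We get $\tilde u_n=u_n(1+O(B^{-3}))$ as long as both resistances are at most $\Lambda B^{-9}$. The two resistances then agree up to a factor $1+o(1)$.

*Step 3: an inequality for $V$.* Let $\mathcal H$ be the set of heavy times for $x$ with $\mathrm{res}(n)\le\Lambda B^{-10}$. Define $D_n$ like $D$, but using only the cells with sizes between $\theta u_nB^{-1/2}$ and $\theta u_nB^{1/2}$. Put
$$F(t)=\sum_{n\in\mathcal H}\ell_nD_n(x_n+tu_n,\theta u_n).$$

For $\tilde x\in X'\cap[x,x+w]$, apply (3.7) along the orbit of $\tilde x$. Take $\psi=\theta\tilde u\chi$, with $\chi$ falling across the chosen zone. The left side is nonnegative. The right side differs from $2F(\tilde x-x)$ by the following errors.

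- We have $Q(\psi)\lesssim\theta^sB^{-10}$, and the quartic term is smaller.
- Times with $\tilde u_n\le3N^{-0.01}$ contribute at most $\theta^sN^{-0.02}$. Every other time in the support of $\chi$ lies in $\mathcal H$ and has $\chi_n=1$.
- Cells of size $\lambda$ contribute at most $N^{o(1)}\min(d^4\lambda^{s-4},d^2\lambda^{s-2})$ to $D(\cdot,d)$. So the omitted cells contribute at most $\theta^sB^{-1/4}N^{o(1)}$.
- The Lipschitz constant of $D_n$ is at most $(\theta u_n)^{s-1}B^{5/4}N^{o(1)}$. By Step 2, replacing the orbit and field of $\tilde x$ by $x_n+(\tilde x-x)u_n$ and $u_n$ costs at most $\theta^sB^{-3/4}N^{o(1)}$.

Consequently
$$F(t)\ge-\theta^sB^{-1/5}\qquad\text{for }90\%\text{ of }t\in[0,w].\tag{3.10}$$

*Step 4: the probability of (3.10).* Consider the segment on which $\mathrm{res}\le\Lambda B^{-10}$. By (S) we may fix its endpoints in time, its initial data and the zone, at polynomial cost. We double the constant in (3.10) and the threshold defining $\mathcal H$ to absorb the approximation. The times discarded in this way are negligible, as in Step 3.

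Condition on the cells of size less than $N^{-3}$, and on the cells whose supports meet the segment. Their coefficients determine the segment and its Jacobi field. The remaining cells are therefore still independent, with their original laws.

The points $x_n$ with $n\in\mathcal H$ are at distance at least $N^{-1.05}/2$ from the rest of the segment. This is much larger than $wu_n$. So for $t\ge C\theta\sqrt B$, the value $F(t)$ is a linear function of unconditioned coefficients. Values of $t$ separated by $C\theta\sqrt B$ involve disjoint sets of cells.

Each such $F(t)$ is symmetric. It contains, with a factor $\gtrsim\theta^s$, the coefficient $\xi_0$ of a cell of size about $\theta/10$ at $x+t+\theta$. Hence $F(t)\ge-2\theta^sB^{-1/5}$ has probability at most $1/2+o(1)$.

Apply Hoeffding's inequality along each progression of step $C\theta\sqrt B$, and average over the progressions. This bounds the probability of (3.10) by $Ce^{-c\sqrt B}$, which beats every power of $N$. ∎

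**Proof of Theorem 3.1:** Suppose a circle has irrational rotation number. Proposition 3.5 and (3.2) supply the hypotheses of Proposition 3.6, with $Y=S^1$ and $N=q_k$.

Suppose the rotation number is rational. By Lemma 3.2 some point is not periodic, so there is an arc $Y$ with pairwise disjoint iterates. Then $\sum_nu_n$ is integrable on $Y$. Every point of $Z$ lies within $N^{-1.05}$ of an endpoint of one of the arcs $g^nY$, $|n|\le N$. Again Proposition 3.6 applies. ∎

**§3.6 Genericity.** Let $\mathcal U_a$ be the set of $\rho\in\mathcal R^r$ with no invariant circle whose steps all lie in $[a,\pi-a]$. It is open, by the uniform Lipschitz bounds of §1.2 and the Arzelà–Ascoli theorem. It is dense, by Theorem 3.1. Every invariant circle has its steps in a compact subinterval of $(0,\pi)$. So the residual set $\bigcap_n\mathcal U_{1/n}$ consists of curves with no invariant circle.

## §4 Escaping orbits and impact oscillators

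**§4.1 An orbit tending to infinity.** The next proposition completes the proof of part (b). It is a version of Mather's connecting theorem [M2]. The corresponding step in [So] uses Le Calvez's topological formulation of that theorem. We give a direct proof with the sub- and supersolutions of Angenent [A].

**Proposition 4.1:** *If $\rho$ is positive and continuous and there is no invariant circle, then some orbit has $\ell_n\to\infty$.*

**Proof:** Consider sequences indexed by $n\ge0$, with steps in $[0,\pi)$. Put $R=L=0$ at a zero step. Call $v$ a *subsolution* if $R(v_n,v_{n+1})\ge L(v_{n-1},v_n)$ for $n\ge1$, and a *supersolution* if the reverse inequality holds. Maxima of subsolutions are subsolutions, and minima of supersolutions are supersolutions.

Call $\pi-(x_{n+1}-x_n)$ the *defect* of a step. Along an orbit it is $\approx1/(1+\ell_n)$, and $|\ell_{n+1}-\ell_n|\le\mathrm{diam}\,\Gamma$. So for each $T$ there is an $m(T)$ such that an orbit starting with $\ell\le T$ accumulates defect at least $10\pi$ in $m(T)$ steps.

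Choose $T_j$ increasing rapidly. In the absence of invariant circles, Birkhoff's theorem [H1, Chapter I] gives an orbit segment $x^j$ from $\ell\le T_j$ to $\ell\ge T_{j+2}$. Start it at its last visit to $\ell\le T_j$. Prolong it by $m(T_{j+1})+1$ steps, whose total defect is at most $1$.

Overlap this prolongation with the beginning of $x^{j+1}$. Translate $x^{j+1}$ by a multiple of $2\pi$ so that it starts above $x^j$ by an amount in $[\pi,3\pi)$. It is then above $x^j$ at the first two times of the overlap, and below at the last two. Taking the minimum on each overlap produces a supersolution $y$. Its steps tend to $\pi$, and its total defect is infinite.

Let $x$ be the supremum of all subsolutions below $y$. These include a translate of every periodic orbit, so $x_n\to\infty$. No step of $x$ equals $\pi$. Otherwise the subsolution inequality would force all later steps to equal $\pi$, contradicting $x\le y$. Thus $x$ is a subsolution.

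If its inequality were strict at some $n$, then $x_n<y_n$, since $y$ is a supersolution. We could then raise $x_n$ slightly, contradicting maximality. Hence $x$ is an orbit.

Suppose $\ell_n\le T$ for infinitely many $n$, and put $m=m(T)$. Take a monotone periodic orbit $v$ whose rotation number is so close to $1/2$ that any $m$ of its consecutive steps have defect at most $3\pi$. Such orbits exist by [B, Theorems 1.1 and 3.1]. Choose $n$ with $\ell_n\le T$, beyond which every step of $y$ exceeds every step of $v$.

Translate $v$ so that $x_n-v_n\in[\pi,3\pi)$. Then $v\le x$ at times $n$ and $n+1$, and $v\le y$ from time $n$ on. But $v_{n+m}>x_{n+m}$. Replacing $x$ by $\max(x,v)$ from time $n$ on gives a larger subsolution below $y$, a contradiction. ∎

**§4.2 The impact oscillator.** Consider a particle obeying $\ddot x+x=0$ that collides elastically with a wall at position $p(t)$, where $p$ is $2\pi$-periodic and $\ddot p+p=\rho>0$. By [B, §7], the collision map is the dual billiard map of the curve with radius of curvature $\rho$, and $\ell_n$ is the relative speed at the $n$th impact. The Main Theorem therefore has the following consequence.

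**Corollary 4.2:** *If the forcing $\rho$ is $C^r$ with $r>3/2$, every motion of the oscillator is bounded. If $r<3/2$, then for a generic forcing in $\mathcal R^r$ there is a motion whose impact speeds tend to infinity.*
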